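\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Aut}{Aut}
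\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\title[Identities in transformation groups]{On identities and probabilistic identities in groups of analytic and algebraic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20P05; Secondary 20E18, 14E07, 14R10}

\begin{document}

\begin{abstract}
Let a profinite group, possibly of infinite rank, act faithfully by analytic transformations on a compact $p$-adic manifold. We prove that its probabilistic identities are coset identities, and that it is virtually solvable or randomly free. It follows that the probabilistic Tits alternative of Larsen and Shalev extends from linear groups to all finitely generated groups of automorphisms of algebraic varieties in characteristic zero. For birational transformations of such varieties, in any dimension, we show that a group satisfying an identity is amenable and that a finitely generated torsion group is finite.
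\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art}
Let $G$ be a profinite group and let $w$ be a non-trivial element of the abstract free group on $x_1,\dots,x_r$. Write $X(G,w)\subseteq G^r$ for the set of solutions of $w=1$. The word $w$ is an \emph{identity} if this set is $G^r$, a \emph{coset identity} if it has an interior point, and a \emph{probabilistic identity} if it has positive Haar measure. When there is no probabilistic identity, $G$ is called \emph{randomly free}: almost every finite tuple is then a basis of an abstract free group. For a residually finite group these terms refer to the profinite completion.

\begin{conjecture*}[Shalev \cite{Sh00}]
A finitely generated pro-$p$ group satisfies an identity as soon as it satisfies {\rm(a)} a probabilistic identity, or {\rm(b)} a coset identity.
\end{conjecture*}

Breuillard and Gelander \cite{BG07} proved (b) for $p$-adic analytic groups. Larsen and Shalev \cite{LS16} asked the same questions for finitely generated residually finite groups. They showed that a finitely generated linear group is virtually solvable or randomly free, a statement known as the \emph{probabilistic Tits alternative}. Kionke, Otmen, Toti, Vannacci and Weigel \cite{KOTVW} obtained this alternative for compact analytic groups over local fields, and derived it from there for several free constructions. All these arguments pass through a linear group. Outside the analytic class the conjecture is described in \cite{HTV26} as wide open.

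The natural non-linear relatives of $\mathrm{GL}_n$ are the groups $\Aut(V)$ and $\Bir(V)$ of automorphisms and of birational transformations of an algebraic variety $V$. They include the polynomial automorphism groups of affine spaces and the Cremona groups. The classical Tits alternative holds for polynomial automorphisms of $\bbC^2$ \cite{La01} and for finitely generated subgroups of the plane Cremona group \cite{Ca11}. To our knowledge it is open for both families in dimension at least three, where it was not even known which subgroups satisfy an identity.

\subsection{Main results}
An \emph{analytic action} of a profinite group on a $p$-adic manifold is a continuous action in which every element acts by an analytic map. The group itself is not required to carry an analytic structure.

\begin{thmABC}\label{thm:A}
Let $G$ be a profinite group with a faithful analytic action on a compact $p$-adic manifold.
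\begin{enumerate}[\rm(i)]
\item There is an open normal subgroup $H$ such that, for every word $w$ in $r$ variables, $X(G,w)$ is the union of a null set and some cosets of $H^r$. In particular, every probabilistic identity is a coset identity.
\item The group $G$ is virtually solvable or randomly free.
\end{enumerate}
\end{thmABC}

\begin{corABC}\label{cor:B}
Both of Shalev's conjectures hold for pro-$p$ groups with a faithful analytic action on a compact manifold over a non-archimedean local field of characteristic zero. Such a group is solvable if it satisfies a probabilistic identity.
\end{corABC}

Letting a compact $p$-adic analytic group act on itself gives the characteristic zero case of \cite[Cor.~B]{KOTVW}. The class in Theorem~\ref{thm:A} is much larger. It contains every closed subgroup of $\Aut(\bbZ_p[\![z_1,\dots,z_d]\!])$, and for $d=1$ these already include all free pro-$p$ groups of finite rank.

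We do not settle Shalev's conjectures in general. What is missing is the case of positive characteristic. Indeed, every finitely generated pro-$p$ group embeds in the Nottingham group \cite{Cam97}, and so acts faithfully and analytically on a disc over $\bbF_p(\!(t)\!)$. Solvability cannot be the conclusion in that setting, by \cite[Cor.~10]{CM07}.

The main application is to algebraic varieties.

\begin{thmABC}\label{thm:C}
Let $V$ be a variety over a field of characteristic zero. Every finitely generated subgroup of $\Aut(V)$ is virtually solvable or randomly free. In particular, it satisfies an identity, a coset identity or a probabilistic identity if and only if it is virtually solvable.
\end{thmABC}

These groups are residually finite by Bass and Lubotzky \cite{BL83}, and they need not be linear. For example, $\Aut(F_n)$ acts faithfully on $\mathrm{SL}_2(\bbC)^n$ and is not linear for $n\geq3$ \cite{FP92}. For birational transformations we prove the following.

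\begin{thmABC}\label{thm:D}
Let $V$ be a variety over a field of characteristic zero and let $\Gamma\leq\Bir(V)$.
\begin{enumerate}[\rm(i)]
\item Either $\Gamma$ is amenable, or it has a finitely generated residually finite subgroup which is randomly free. In particular, $\Gamma$ is amenable if it satisfies an identity.
\item If $\Gamma$ is a finitely generated torsion group, then it is finite.
\end{enumerate}
\end{thmABC}

Part (ii) solves the general Burnside problem for the complex Cremona groups of all dimensions. It is known for $\Aut(V)$ \cite{BL83} and for the plane Cremona group \cite{Ca11}; we know of no reference for the general case.

The proofs build on several earlier ideas. The interpolation of an analytic map by a $p$-adic flow is due to Bell and Poonen \cite{Be06,Po14}. Cantat and Xie \cite{CX18} used such flows, and the Lie algebras they generate, to study group actions on varieties. Our passage from varieties to $p$-adic discs follows \cite{BL83,CX18} and Cornulier's proof that Cremona groups are sofic \cite{Co13}. Theorem~\ref{thm:D}(ii) needs only this passage and Gromov's theorem.

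The main new step is Proposition~\ref{prop:lie}. It handles Lie algebras of infinite dimension and coset representatives which need not fix any point, and it avoids Cartan's classification of primitive Lie algebras. It combines the filtrations familiar from that theory \cite{Gu68} with Ab\'ert's method of perturbing a trajectory \cite{Ab05}.

\subsection*{Notational conventions}
Words are abstract group words, and $|p|=p^{-1}$. A variety is a geometrically integral separated scheme of finite type over a field. Varieties and manifolds have pure dimension $d\geq1$. Groups act on manifolds from the right, and hence on functions from the left by $(gf)(x)=f(xg)$.

\section{Preliminaries}

\subsection{Probabilistic identities}
A continuous epimorphism carries Haar measure to Haar measure and solutions to solutions. Hence a profinite group with a randomly free quotient is randomly free. We use the linear case in the following form.

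\begin{thm}[{\cite[Thm.~1.1]{LS16}}]\label{thm:LS}
A finitely generated linear group which satisfies a probabilistic identity, in particular one which satisfies a coset identity, is virtually solvable.
\end{thm}

\begin{corollary}\label{cor:simple}
Let $\fr s$ be a finite-dimensional simple Lie algebra over $\bbQ_p$. A non-trivial word in $r$ variables does not vanish on any non-empty open subset of $\Aut(\fr s)^r$.
\end{corollary}

\begin{proof}
Let $\mathbf A$ be the algebraic group of automorphisms of $\fr s$. Its Lie algebra is $\ad\fr s$, and every neighbourhood of $1$ in $\mathbf A^\circ(\bbQ_p)$ is Zariski dense in $\mathbf A^\circ$. A word vanishing near $(a_1,\dots,a_r)$ therefore vanishes on $\prod_i a_i\mathbf A^\circ(\bbQ_p)$. By Tits' theorem \cite{Ti72}, $\mathbf A^\circ(\bbQ_p)$ contains a free group of rank two. Together with the $a_i$ it generates a group $\Delta$ which is not virtually solvable. But the word is a coset identity with respect to the finite index subgroup $\Delta\cap\mathbf A^\circ(\bbQ_p)$, contrary to Theorem~\ref{thm:LS}.
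\end{proof}

\subsection{Tate series and Banach--Lie algebras}
Banach spaces are ultrametric and defined over $\bbQ_p$. A \emph{Tate series} is a power series in finitely many variables whose coefficients lie in a Banach space and tend to $0$. It defines a function on $\bbZ_p^m$. A non-zero Tate series does not vanish on any non-empty open set, and for $m=1$ it has finitely many zeros. We call these facts the \emph{identity principle}. They reduce to the scalar case by applying continuous functionals.

A \emph{Banach--Lie algebra} is a Banach space $\fr g$ with a Lie bracket such that $\|[Y,Z]\|\leq\|Y\|\|Z\|$. Put
\[
\fr g_0=\{Y\in\fr g:\|Y\|\leq p^{-2}\},\qquad
\fr g^{(0)}=\fr g,\qquad \fr g^{(n+1)}=\overline{[\fr g^{(n)},\fr g^{(n)}]}.
\]
The Hausdorff series makes $\fr g_0$ a topological group \cite[Ch.~II, \S8]{Bou}. Its product $*$ satisfies
\begin{equation}\label{eq:trotter}
\|Y*Z\|\leq\max(\|Y\|,\|Z\|),\qquad Y+Z=\lim_{n\to\infty}p^{-n}\bigl((p^nY)*(p^nZ)\bigr).
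\end{equation}
The subgroups $\fr g_0\cap\fr g^{(n)}$ form a normal series with abelian factors. The map $Y\mapsto e^{\ad Y}$ is a continuous homomorphism from $\fr g_0$ to the group of isometric automorphisms of $\fr g$, and $e^{t\ad Y}$ is a Tate series in $t$.

\subsection{Analytic transformations}\label{ss:flows}
A compact $p$-adic manifold $M$ is a disjoint union of finitely many copies of $\bbZ_p^d$ \cite[Pt.~II, Ch.~III, App.~2]{Se65}. Fix such a decomposition and an integer $k\geq0$. Divide $M$ into the balls $a+p^k\bbZ_p^d$, with coordinates $y=(x-a)/p^k$. Let $\cA_k$ be the Banach algebra of functions given on each ball by a Tate series in $y$, normed by the largest absolute value of a coefficient. Its bounded derivations are the vector fields with coefficients in $\cA_k$. Under the operator norm they form a Banach--Lie algebra $\fr V_k$.

Let $\cD_k$ consist of the maps $M\to M$ which on each ball have the form
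\[
y\longmapsto y+p^2\phi(y),
\]
where $\phi$ is a Tate series with coefficients in $\bbZ_p^d$. As operators on $\cA_k$, these are exactly the algebra automorphisms $h$ with $\|h-1\|\leq p^{-2}$. So $\cD_k$ is a group.

For $h\in\cD_k$ the operator $\log h$ is defined and has norm at most $p^{-2}$, and
\[
h^t=\exp(t\log h)\qquad(t\in\bbZ_p)
\]
is a Tate series in $t$. The equation $h^t(ff')=h^t(f)h^t(f')$ holds for integers $t$, hence for all $t$. Thus $h^t\in\cD_k$, and comparing linear terms shows that $\log h\in\fr V_k$. It is the velocity field of the flow $x\mapsto xh^t$. We also have $\log(hh')=\log h*\log h'$. In particular $\log h^n=n\log h$, so $\cD_k$ is torsion-free.

\begin{lemma}\label{lem:uniform}
Let $G$ be a profinite group with a faithful analytic action on $M$. Then $H\subseteq\cD_k$ for some $k$ and some open normal subgroup $H$. For $h\in H$, the map $t\mapsto h^t$ is a continuous homomorphism $\bbZ_p\to H$.
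\end{lemma}

\begin{proof}
The elements preserving each copy of $\bbZ_p^d$ form an open subgroup $G_1$. Let $C_m$ be the set of $g\in G_1$ such that, for every $a\in M$, there is $F_{g,a}\in\bbZ_p[\![z_1,\dots,z_d]\!]^d$ with
\[
(a+p^mz)g=F_{g,a}(z)\qquad\text{for all }z\in p\bbZ_p^d .
\]
The series $F_{g,a}$ is unique. It lies in a compact space on which evaluation at each $z\in p\bbZ_p^d$ is continuous. Hence $C_m$ is closed, and $F_{g,a}$ depends continuously on $g\in C_m$.

By compactness of $M$, an element of $G_1$ is given by Tate series on all balls of some fixed radius. The coefficients are bounded independently of the choice of centres, and a further rescaling makes them integral. So $G_1=\bigcup_m C_m$. Moreover $C_mC_{m'}\subseteq C_{m+m'}$, because $F(p^{m'}z)=F(0)+p^{m'}F_1(z)$ with $F_1$ integral and $F_1(0)=0$. By Baire's theorem some $C_m$ contains a coset $Ug$ of an open subgroup $U$. Then $U=(Ug)g^{-1}\subseteq C_n$ for some $n$.

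Put $k=2n+2$. In the coordinate $y$ centred at $a$, an element $u\in U$ is given by
\[
y\longmapsto p^{-k}\bigl(F_{u,a}(p^{n+2}y)-a\bigr).
\]
The coefficients of degree $j\geq2$ are divisible by $p^{j(n+2)-k}$. So they are divisible by $p^2$ and tend to $0$. By continuity, the part of degree at most one is congruent to $y$ modulo $p^2$ when $u$ is close to $1$. As there are finitely many balls, $\cD_k$ contains an open normal subgroup $H$ of $G$.

Finally, $H$ is compact and acts faithfully. It is therefore closed in the space of maps $M\to M$ with pointwise convergence, and it carries the induced topology. The map $t\mapsto h^t$ is continuous into that space and sends $\bbZ$ into $H$, which gives the last claim.
\end{proof}

\section{Twisted identities in Banach--Lie algebras}

\begin{definition}
A Banach--Lie algebra $\fr g$ satisfies a \emph{twisted identity} if there are a non-trivial word $w$ and isometric automorphisms $\alpha_1,\dots,\alpha_r$ of $\fr g$ such that
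\begin{equation}\label{eq:twisted}
w\bigl(\alpha_1e^{\ad Y_1},\dots,\alpha_re^{\ad Y_r}\bigr)=1
\end{equation}
for all $Y_1,\dots,Y_r\in\fr g_0$.
\end{definition}

This section proves the following statement.

\begin{proposition}\label{prop:lie}
If $\fr g$ satisfies a twisted identity, then every closed subalgebra of finite codimension contains $\fr g^{(n)}$ for some $n$.
\end{proposition}

Throughout, $w=s_\ell\cdots s_1$ is the reduced form of $w$, with $s_j=x_{i_j}^{\varepsilon_j}$ and $\varepsilon_j=\pm1$. We exclude two configurations, one of finite and one of infinite dimension.

\begin{lemma}\label{lem:finite}
Let $\fr k$ be a Banach--Lie algebra with a closed ideal $\fr n$ such that $\fr s=\fr k/\fr n$ is finite-dimensional and simple. Then $\fr k$ satisfies no twisted identity.
\end{lemma}

\begin{proof}
Assume \eqref{eq:twisted}. Put $\fr n_0=\fr n$ and $\fr n_j=\alpha_{i_j}^{\varepsilon_j}\fr n_{j-1}$. Taking all $Y_i=0$ shows that $\fr n_\ell=\fr n_0$. Let $N$ be the set of these ideals, and identify $\fr k/\fr q$ with $\fr s$ once for each $\fr q\in N$. The members of $N$ are distinct ideals with non-abelian simple quotients, so the map $\fr k\to\bigoplus_{\fr q\in N}\fr k/\fr q$ is onto.

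Put $c_j=(\fr n_{j-1},i_j)$ if $\varepsilon_j=1$ and $c_j=(\fr n_j,i_j)$ if $\varepsilon_j=-1$. Let $J$ be the set of these pairs. For $c=(\fr q,i)\in J$, the operator $\alpha_ie^{\ad Y_i}$ induces an isomorphism $\fr k/\fr q\to\fr k/\alpha_i\fr q$. Under our identifications it is an automorphism $a_ce^{\ad y_c}$ of $\fr s$. Here $a_c$ is induced by $\alpha_i$, and $y_c$ is the image of $Y_i$ in $\fr k/\fr q$. By the surjectivity above, the tuples $(y_c)_{c\in J}$ cover a neighbourhood of $0$ in $\fr s^J$. So the tuples $(a_ce^{\ad y_c})_{c\in J}$ cover a non-empty open subset of $\Aut(\fr s)^J$.

By \eqref{eq:twisted}, the word $\xi_{c_\ell}^{\varepsilon_\ell}\cdots\xi_{c_1}^{\varepsilon_1}$ in variables $\xi_c$ vanishes on this subset. The substitution $\xi_{(\fr q,i)}\mapsto x_i$ turns it into $w$, so it is non-trivial. This contradicts Corollary~\ref{cor:simple}.
\end{proof}

Call a subalgebra of $\fr k$ a \emph{point} if it is a maximal proper subalgebra, is closed of finite codimension, and contains no ideal of $\fr k$ of finite codimension. The model is the subalgebra of all vector fields vanishing at a given point of a disc.

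For a finite set $S$ of points, define
\[
\fr a_0(S)=\bigcap_{\fr m\in S}\fr m,\qquad
\fr a_{j+1}(S)=\{Y\in\fr a_j(S):[Y,\fr k]\subseteq\fr a_j(S)\},
\]
with $\fr a_0(\varnothing)=\fr k$. Thus $\fr a_{j+1}(S)$ is the kernel of the action of $\fr a_j(S)$ on $\fr k/\fr a_j(S)$. By induction, each $\fr a_j(S)$ is a subalgebra of finite codimension. We say that a point $\fr m$ is \emph{free over} $S$ if it contains no $\fr a_j(S)$. In that case $\fr m\notin S$. Every point is free over $\varnothing$, and isometric automorphisms preserve points and freeness.

\begin{lemma}\label{lem:move}
Let $S$ and $T$ be finite sets of points and let $\fr m$ be free over $S$. There is $Y\in\fr k_0$ such that $e^{\ad Y}$ fixes every member of $S$ and $e^{\ad Y}\fr m$ is free over $T$.
\end{lemma}

\begin{proof}
The descending chain $\fr a_j(S)+\fr m$ becomes stationary, at a subspace $\fr p$ which strictly contains $\fr m$. Since
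\[
[\fr a_{j+1}(S)+\fr m,\ \fr a_{j+1}(S)+\fr m]\subseteq\fr a_j(S)+\fr m,
\]
$\fr p$ is a subalgebra, and maximality gives $\fr p=\fr k$. So $\fr m$ has a finite-dimensional vector space complement $\fr e\subseteq\fr a_0(S)$. Let $\fr e_0$ be the lattice $\fr e\cap\fr k_0$. For $Y\in\fr e_0$, each member of $S$ is a closed subalgebra containing $Y$, and is therefore fixed by $e^{\ad Y}$.

Suppose that no $Y\in\fr e_0$ has the second property. Then the closed sets
\[
\{Y\in\fr e_0: e^{-\ad Y}\fr a_j(T)\subseteq\fr m\}\qquad(j\geq0)
\]
cover $\fr e_0$. By Baire's theorem one of them has an interior point; fix this $j$. For $Z\in\fr a_j(T)$, the map $Y\mapsto e^{-\ad Y}Z+\fr m$ is a Tate series on $\fr e_0$ with values in $\fr k/\fr m$. It is zero by the identity principle. Taking homogeneous parts, we get
\[
(\ad Y)^n\,\fr a_j(T)\subseteq\fr m\qquad\text{for all }Y\in\fr e,\ n\geq0.
\]
By the Poincar\'e--Birkhoff--Witt theorem and polarisation, the enveloping algebra $U(\fr k)$ is spanned by the products $uY^n$ with $u\in U(\fr m)$ and $Y\in\fr e$. Hence $\fr m$ contains the ideal generated by $\fr a_j(T)$. This ideal has finite codimension, which is impossible for a point.
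\end{proof}

\begin{lemma}\label{lem:infinite}
A Banach--Lie algebra $\fr k$ which has a point satisfies no twisted identity.
\end{lemma}

\begin{proof}
Assume \eqref{eq:twisted}. The group $K=\{e^{\ad Y}:Y\in\fr k_0\}$ is normalised by the $\alpha_i$. Fix a point $\fr m_0$. Each $\beta\in\alpha_1K\times\dots\times\alpha_rK$ defines a trajectory $\fr m_j=s_j(\beta)\fr m_{j-1}$, and $\fr m_\ell=\fr m_0$ by \eqref{eq:twisted}. We show by induction on $j\leq\ell$ that $\beta$ can be chosen so that $\fr m_q$ is free over $\{\fr m_0,\dots,\fr m_{q-1}\}$ for all $q\leq j$. For $j=\ell$ this gives $\fr m_\ell\neq\fr m_0$, a contradiction.

The case $j=0$ is clear. Let $\beta$ work for $j-1$ and put $\sigma=s_j(\beta)$. Apply Lemma~\ref{lem:move} to $\fr m_{j-1}$ with
\[
S=\{\fr m_0,\dots,\fr m_{j-2}\},\qquad T=\sigma^{-1}\{\fr m_0,\dots,\fr m_{j-1}\}.
\]
We obtain $\kappa\in K$ which fixes every member of $S$ and is such that $\sigma\kappa\fr m_{j-1}$ is free over $\{\fr m_0,\dots,\fr m_{j-1}\}$. Replace $\beta_{i_j}$ by $(\sigma\kappa)^{\varepsilon_j}$. This element still lies in $\alpha_{i_j}K$, and the letter $s_j$ now takes the value $\sigma\kappa$.

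It remains to check that each step $q<j$ of the trajectory is unchanged. If $s_q=s_j$, then $\fr m_{q-1}\in S$ and $\sigma\kappa\fr m_{q-1}=\fr m_q$. If $s_q=s_j^{-1}$, then $q\leq j-2$ because $w$ is reduced. So $\fr m_q\in S$ and $\sigma\kappa\fr m_q=\fr m_{q-1}$. The other steps do not involve $\beta_{i_j}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
Suppose that $\fr h$ is a closed subalgebra of finite codimension containing no $\fr g^{(n)}$. The chain $\fr g^{(n)}+\fr h$ is stationary from some index $n_0$ on. Put $\fr k=\fr g^{(n_0)}$. Then
\[
\fr k\cap\fr h\neq\fr k,\qquad \fr k=\fr k^{(j)}+(\fr k\cap\fr h)\quad\text{for all }j .
\]
The $\alpha_i$ preserve $\fr k$, so the twisted identity restricts to $\fr k$. Choose a maximal proper subalgebra $\fr m$ of $\fr k$ containing $\fr k\cap\fr h$. It is closed of finite codimension, and it contains no $\fr k^{(j)}$.

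By Lemma~\ref{lem:infinite}, $\fr m$ is not a point. So it contains an ideal $\fr c$ of $\fr k$ of finite codimension, which we may take to be closed. The finite-dimensional algebra $\fr k/\fr c$ is not solvable, since $\fr c$ contains no $\fr k^{(j)}$. It therefore has a simple quotient, contrary to Lemma~\ref{lem:finite}.
\end{proof}

\section{Probabilistic identities in groups of analytic transformations}

Let $G$ be a profinite group with a faithful analytic action on a compact $p$-adic manifold $M$. Fix $H$ and $k$ as in Lemma~\ref{lem:uniform}.

\begin{proof}[Proof of Theorem~\ref{thm:A}(i)]
Put $X=X(G,w)$, let $\mu$ be the Haar measure of $G^r$, and let $X_0\subseteq X$ be the support of the restriction of $\mu$ to $X$. As $X\smallsetminus X_0$ is null, it suffices to prove $X_0H^r\subseteq X$.

Fix $h=(h_1,\dots,h_r)\in H^r$. For $g\in X$, moving the entries of $g$ to the right gives
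\[
w(gh^t)=\bigl(u_\ell h_{i_\ell}u_\ell^{-1}\bigr)^{\varepsilon_\ell t}\cdots\bigl(u_1h_{i_1}u_1^{-1}\bigr)^{\varepsilon_1t},
\]
with $u_j\in G$ independent of $t$. The conjugates lie in $H$, so this is a Tate series in $t$ with values in the bounded operators on $\cA_k$. Hence $\{t\in\bbZ_p:gh^t\in X\}$ is finite or equal to $\bbZ_p$.

Let $X_h$ be the closed set of those $g\in X$ for which it is $\bbZ_p$. For any $g\in G^r$, only finitely many $t$ satisfy $gh^t\in X\smallsetminus X_h$. By invariance of $\mu$ and Fubini's theorem,
\[
\mu(X\smallsetminus X_h)=\int_{G^r}\int_{\bbZ_p}\mathbf 1_{X\smallsetminus X_h}(gh^t)\,dt\,d\mu(g)=0 .
\]
Thus $X_0\subseteq X_h$, and $t=1$ gives $X_0h\subseteq X$.
\end{proof}

We next attach a Lie algebra to $G$. The group acts on all analytic vector fields by $\Ad(g)Y=gYg^{-1}$, and $H$ acts isometrically on $\fr V_k$. Let $\fr W$ be the space of fields whose $G$-orbit lies in $\fr V_k$, with the norm
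\[
\|Y\|_G=\max_{g\in G}\|\Ad(g)Y\|.
\]
The maximum may be taken over a transversal of $H$. Since convergence in $\fr V_k$ implies pointwise convergence, $\fr W$ is complete. So it is a Banach--Lie algebra on which $G$ acts isometrically.

Let $h\in H$ and $g\in G$. Differentiating $gh^tg^{-1}=(ghg^{-1})^t$ gives $\Ad(g)\log h=\log(ghg^{-1})$. Therefore $\log h\in\fr W$ and $\|\log h\|_G\leq p^{-2}$. Also $\Ad(h^t)=e^{t\ad\log h}$ on $\fr V_k$, and hence on $\fr W$.

Let $\fr g$ be the closed linear span of $\log H$ in $\fr W$, with the norm $\|\cdot\|_G$. It is $G$-invariant. Differentiating $\Ad(h^t)$ shows that it is invariant under each $\ad\log h$, so it is a Banach--Lie algebra. The logarithm embeds $H$ in the group $(\fr g_0,*)$.

\begin{lemma}\label{lem:extend}
If $G$ satisfies a coset identity, then $\fr g$ satisfies a twisted identity.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:A}(i), a non-trivial word $w$ vanishes on some $g_1H\times\dots\times g_rH$. Put $\alpha_i=\Ad(g_i)$. Then \eqref{eq:twisted} holds for all $Y_i\in\log H$. By Zorn's lemma there is a subgroup $\Lambda$ of $(\fr g_0,*)$ which contains $\log H$ and is maximal such that \eqref{eq:twisted} holds for all $Y_i\in\Lambda$. By continuity $\Lambda$ is closed, and so it is stable under multiplication by $\bbZ_p$.

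Suppose that $Y\in\fr g_0$ and $p^nY\in\Lambda$. Any $r$ elements of $\langle\Lambda,Y\rangle$ can be written as $*$-products of elements of $\Lambda$ and factors $\pm Y$. Replace each factor $\pm Y$ by $\pm tY$. The left side of \eqref{eq:twisted} becomes a Tate series in $t$. It equals $1$ on $p^n\bbZ_p$, and hence at $t=1$. By maximality, $Y\in\Lambda$.

It now follows from \eqref{eq:trotter} that $\Lambda$ is closed under addition. By the previous paragraph it then contains every element of $\fr g_0$ in the $\bbQ_p$-span of $\log H$. These elements are dense in $\fr g_0$, so $\Lambda=\fr g_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii)]
Suppose that $G$ is not randomly free. By part (i) and Lemma~\ref{lem:extend}, $\fr g$ satisfies a twisted identity. For $x\in M$, the fields in $\fr g$ vanishing at $x$ form a closed subalgebra of codimension at most $d$. It contains some $\fr g^{(n)}$ by Proposition~\ref{prop:lie}. Thus $M$ is the union of the increasing closed sets
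\[
M_n=\{x\in M:\text{every field in }\fr g^{(n)}\text{ vanishes at }x\}.
\]
By Baire's theorem, for large $n$ the set $M_n$ has an interior point in each of the finitely many balls of radius $p^{-k}$. The fields are Tate series on these balls, so $\fr g^{(n)}=0$. Hence $(\fr g_0,*)$ is solvable, and so is $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Restrict scalars to the closure of $\bbQ$ in the local field and apply Theorem~\ref{thm:A}. A virtually solvable pro-$p$ group is solvable, and so satisfies an identity.
\end{proof}

\section{Automorphisms and birational transformations}

\subsection{Reduction to a disc}
Let $\cG_{d,p}$ be the group of $\bbZ_p$-algebra automorphisms of the local ring $\bbZ_p[\![z_1,\dots,z_d]\!]$. It is profinite, through its action on the quotients by the powers of the maximal ideal. Its elements are the tuples $F$ of $d$ power series with $F(0)\in p\bbZ_p^d$ and $DF(0)\in\mathrm{GL}_d(\bbZ_p)$. Evaluation gives a faithful analytic action on $p\bbZ_p^d$, so Theorem~\ref{thm:A} applies to all its closed subgroups.

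The group $\cG_{1,p}$ maps onto $\Aut(\bbF_p[\![z]\!])$. The free pro-$p$ subgroups provided by \cite{Cam97} lift along this map, which justifies the remark after Corollary~\ref{cor:B}.

The next proposition is the construction of \cite{BL83,Co13,CX18}, with the bounds that we need.

\begin{proposition}\label{prop:reduce}
Let $V$ be a variety of dimension $d$ over a field of characteristic zero. Let $\Gamma\leq\Bir(V)$ be generated by a finite symmetric set $\Sigma$. There is $C>0$ such that, for infinitely many primes $p$, there are a transitive left $\Gamma$-set $\Omega_p$ and a non-empty finite subset $E_p\subseteq\Omega_p$ with these properties:
\begin{enumerate}[\rm(i)]
\item the point stabilisers of $\Omega_p$ embed in $\cG_{d,p}$;
\item $|E_p|\leq2p^d$ and $\sum_{s\in\Sigma}|sE_p\smallsetminus E_p|\leq C|E_p|/p$;
\item if $\Gamma\leq\Aut(V)$, then $\Omega_p=E_p$.
\end{enumerate}
\end{proposition}

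\begin{proof}
Replace $V$ by its smooth locus, which is invariant under $\Aut(V)$. By spreading out \cite[\S3.2]{Po17}, $V$ has a smooth separated model $\cV$ of finite type over a finitely generated subring $R$ of the ground field, with geometrically irreducible fibres of dimension $d$. We may also arrange that each $s\in\Sigma$ is induced by an open immersion $\cU\to\cV$ over $R$, where $\cU\subseteq\cV$ is open and meets every fibre. If $\Gamma\leq\Aut(V)$, we take $\cU=\cV$.

By Cassels' theorem \cite{Cas76}, $R$ embeds in $\bbZ_p$ for infinitely many primes $p$. Fix such an embedding and extend scalars to $\bbZ_p$. The Lang--Weil estimates are uniform in families \cite[Thm.~7.7.1]{Po17}. So there is $C_0$, independent of $p$ and of the embedding, such that for large $p$
\[
\tfrac12p^d\leq|\cV(\bbF_p)|\leq2p^d,\qquad |\cV(\bbF_p)\smallsetminus\cU(\bbF_p)|\leq C_0p^{d-1}.
\]

The group $\Gamma$ acts faithfully on the function field $L$ of $\cV_{\bbQ_p}$, by $\gamma f=f\circ\gamma^{-1}$. It therefore acts on the set of subrings of $L$. Let $E$ be the set of local rings $\mathcal O_x\subseteq L$ of $\cV_{\bbZ_p}$ at the points $x\in\cV(\bbF_p)$. These rings are distinct because $\cV$ is separated. For $x\in\cU(\bbF_p)$ and $s\in\Sigma$ we have $s\mathcal O_x=\mathcal O_{s(x)}$. Hence $E$ satisfies (ii) with $C=2C_0|\Sigma|$, and $E$ is invariant when $\cU=\cV$. Both sides of the second inequality in (ii) are additive over $\Gamma$-orbits. So (ii) and (iii) hold for $E_p=E\cap\Omega_p$, where $\Omega_p$ is a suitable orbit meeting $E$.

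Since $L$ is the field of fractions of $\mathcal O_x$, the stabiliser of $\mathcal O_x$ acts faithfully on this ring, and hence on its completion. By smoothness the completion is $\bbZ_p[\![z_1,\dots,z_d]\!]$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Gamma\leq\Aut(V)$ be finitely generated. By Proposition~\ref{prop:reduce}, a subgroup of some finite index $n$ embeds in some $\cG_{d,p}$. So $\Gamma$ embeds in the profinite group $\cG_{d,p}\wr\mathrm{Sym}(n)$, which has a faithful analytic action on $n$ copies of $p\bbZ_p^d$. Apply Theorem~\ref{thm:A} to the closure $G$ of $\Gamma$. If $G$ is virtually solvable, so is $\Gamma$. Otherwise $G$ is a randomly free quotient of $\widehat\Gamma$, so $\Gamma$ is randomly free. The last assertion follows because virtually solvable groups satisfy identities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
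Suppose that $\Gamma$ is not amenable. Passing to a subgroup, we may assume that it is finitely generated. The sets $E_p$ form a F\o lner sequence in the disjoint union of the $\Omega_p$, so this $\Gamma$-set has an invariant mean. A group which acts on a set with an invariant mean and amenable stabilisers is amenable \cite{Ro81}. Hence some stabiliser is not amenable, and it contains a finitely generated non-amenable subgroup $\Delta$.

The group $\Delta$ embeds in $\cG_{d,p}$, so it is residually finite. Its closure there is not virtually solvable, and is therefore randomly free by Theorem~\ref{thm:A}. Thus $\Delta$ is randomly free. In particular it satisfies no identity.
\end{proof}

\subsection{Torsion groups}

\begin{lemma}\label{lem:torsion}
The group $\cG_{d,p}$ has a torsion-free subgroup of index at most $p^{5d^2}$.
\end{lemma}

\begin{proof}
The group acts on the set $p\bbZ_p^d/p^4\bbZ_p^d$, of size $p^{3d}$. On the stabiliser of $0$, the derivative at $0$ defines a homomorphism to $\mathrm{GL}_d(\bbZ/p^2\bbZ)$. Its kernel has index at most $p^{3d+2d^2}\leq p^{5d^2}$ in $\cG_{d,p}$. For $F$ in this kernel, $p^{-2}F(p^2y)$ is a Tate series congruent to $y$ modulo $p^2$. So the kernel embeds in the group $\cD_0$ of the manifold $\bbZ_p^d$, which is torsion-free by \S\ref{ss:flows}.
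\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)]
Take $p$, $\Omega_p$ and $E_p$ as in Proposition~\ref{prop:reduce}. As $\Gamma$ is a torsion group, Lemma~\ref{lem:torsion} shows that the stabilisers have order at most $p^{5d^2}$. Fix $\omega\in\Omega_p$ and put $A=\{\gamma\in\Gamma:\gamma\omega\in E_p\}$. Then
\[
0<|A|\leq2p^{6d^2},\qquad |sA\smallsetminus A|\leq C|A|/p\quad(s\in\Sigma).
\]
Let $n=\lfloor p/(2C)\rfloor$. If $\gamma$ has word length at most $n$, then $|\gamma A\smallsetminus A|\leq nC|A|/p\leq|A|/2$, and so $\gamma\in AA^{-1}$. The ball $B(n)$ of radius $n$ in $\Gamma$ therefore has at most $4p^{12d^2}$ elements.

Letting $p$ vary, we find $C'$ such that $|B(n)|\leq C'n^{12d^2}$ for infinitely many $n$. By Gromov's theorem in the form of van den Dries and Wilkie \cite{DW84}, a polynomial bound at infinitely many radii makes $\Gamma$ virtually nilpotent. A finitely generated virtually nilpotent torsion group is finite.
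\end{proof}

For birational groups the sets $\Omega_p$ may be infinite, which is why Theorem~\ref{thm:D}(i) yields only amenability. We have not been able to answer the following question.

\begin{prob}
Let $V$ be a complex variety. Is every finitely generated subgroup of $\Bir(V)$ which satisfies an identity virtually solvable?
\end{prob}

\end{document}
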